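\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Enc}{Enc}

\title{From Robust to Private Estimation:\\ Optimal or Efficient, but Not Both}
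\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A robust estimator can be made differentially private at a small additive cost in samples, but the known conversion takes exponential time. We prove that its guarantee can be matched in polynomial time, for all tasks that have a polynomial-time robust estimator, if and only if $\NP\subseteq\BPP$. Otherwise there is an explicit task on which no efficient private algorithm improves on subsample-and-aggregate by a polynomial factor. There is also a class of inhomogeneous random graphs whose edge density can be found exactly, both by an efficient robust algorithm and by an inefficient node-private one, while efficient node-private algorithms with polynomially small $\eps$ do no better than the Laplace mechanism.

The proofs rest on (1) a regression task in which a private estimator must certify a property of the design that a robust estimator may simply assume, and (2) a short algebraic proof that the nearest codeword problem in length $d$ is $\NP$-hard to approximate within $d^{1-c}$ for every $c>0$.
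\end{abstract}

\tableofcontents

\section{Introduction}

A statistician who publishes an estimate may have two worries about individual records. Some of them may have been tampered with, and the estimate may give one of them away. Robust statistics addresses the first worry and differential privacy \cite{DMNS06} the second. Both limit the influence of a few records, and they have been studied together since the work of Dwork and Lei \cite{DL09}.

If running time is ignored, robustness implies privacy. Suppose a robust estimator needs $m$ samples and returns a $D$-bit number. Hopkins, Kamath, Majid and Narayanan \cite{HKMN23} and Asi, Ullman and Zakynthinou \cite{AUZ23} showed how to derive from it an $\eps$-private estimator that needs $O(m+D/\eps)$ samples. Their mechanism searches over all modifications of the dataset, which takes exponential time. The efficient general-purpose alternative is subsample-and-aggregate \cite{NRS07}. It makes no use of robustness and needs $O(mD/\eps)$ samples.

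The additive bound has been reached in polynomial time one task at a time, often through the sum-of-squares method. Examples are means and covariances \cite{HKM22,HKMN23}, and the edge density of random graphs under node privacy. For the last of these, Chen, Ding, Hua and Steurer \cite{CDHS24} matched the exponential-time algorithm of Borgs et al.\ \cite{BCSZ18}. An efficient robust estimator was already available \cite{AJK22}, but they had to design a new one whose robustness has a sum-of-squares proof. Efficient node-private algorithms have also been found for graphon estimation \cite{CDd24}, community recovery \cite{MKLZ26} and degree reduction \cite{ASS26}, each by a method suited to the problem. This record raises a general question:
\begin{center}
\emph{Does every task with an efficient robust estimator have an efficient private estimator\\ that is as good as the one given by the exponential-time conversion?}
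\end{center}

Earlier lower bounds do not answer it. Georgiev and Hopkins \cite{GH22} derive hardness of private estimation from hardness of robust estimation, so their method cannot separate the two. Linder et al.\ \cite{LRSS25} and Steinke and Steinke \cite{SS25} prove query lower bounds for private algorithms that treat a statistic as a black box. These are the closest results we know, but they leave room for an algorithm that reads the code of the estimator or ignores it. Cryptographic lower bounds are known for releasing synthetic data \cite{DNR09,UV11} and for private learning as compared with online learning \cite{BCD24}. They do not concern robust estimation.

We show that the answer is no, under the weakest assumption possible: the answer is yes exactly when $\NP\subseteq\BPP$. The loss is also essentially as large as possible. For one explicit task, efficient private estimators need the product $mD/\eps$, up to an arbitrarily small power of $m$. The lower bound applies to every polynomial-time algorithm, and it carries over to node-private edge density estimation.

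\subsection{Results}

We begin with the definitions used in the statements.

\begin{definition}[Distance, differential privacy]
For datasets $X,X'$ of $n$ samples, $\dist(X,X')$ is the number of positions where they differ. For $n$-node graphs, it is the least number of nodes whose rewiring turns one into the other. An algorithm $\cM$ is $(\eps,\delta)$-private if
\[
\Pr[\cM(X)\in E]\le e^{\eps}\Pr[\cM(X')\in E]+\delta
\]
for all events $E$ whenever $\dist(X,X')\le1$. It is $\eps$-private if this holds with $\delta=0$. For graphs we say node-private. We call $X'$ an $\eta$-corruption of $X$ if $\dist(X,X')\le\eta n$.
\end{definition}

\begin{definition}[Estimation task]
A task specifies, for each size parameter $d$, a set of distributions on strings of length $\mathrm{poly}(d)$, a parameter $\theta(P)\in\{0,\dots,2^D-1\}$ for each of these distributions $P$, and a tolerance $\alpha\ge0$. An answer is \emph{correct} if it is within $\alpha$ of $\theta(P)$. An \emph{estimator with $n$ samples} is an algorithm that, for every $P$, is correct with probability at least $2/3$ on $X\sim P^n$.
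\end{definition}

\begin{definition}[Robust estimator]
A deterministic algorithm $f$ with outputs in $\{0,\dots,2^D-1\}$ is a \emph{robust estimator with sample complexity $m$} if the following holds for every $P$ and $n\ge m$. With probability at least $0.99$ over $X\sim P^n$, the answer $f(X')$ is correct for every $\frac1{10}$-corruption $X'$ of $X$.
\end{definition}

Throughout, parameters are functions of $d$ that can be computed in time $\mathrm{poly}(d)$. We assume that $\eps\le1$ and that $D,m,n,1/\eps$ are polynomially bounded. Guarantees are required for all sufficiently large $d$. For graphs, the number of nodes plays the role of $d$.

\paragraph{General tasks.}
Our main theorem answers the question above.

\begin{theorem}[Efficient robustness versus efficient privacy]\label{thm:equiv}
The following are equivalent.
\begin{enumerate}
\item[(a)] $\NP\subseteq\BPP$.
\item[(b)] Every task that has a polynomial-time robust estimator with sample complexity $m$ has, for every $\eps$, a polynomial-time $\eps$-private estimator with $O(m+D/\eps)$ samples.
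\item[(c)] For some $c>0$, every such task has a polynomial-time $1$-private estimator with $O(m+m^{1-c}D)$ samples.
\end{enumerate}
\end{theorem}

\paragraph{Symmetric regression.}
A single task accounts for the implication from (c) to (a). Let $\F=\F_{2^D}$, with its elements labelled $0,\dots,2^D-1$. A \emph{design} is a distribution $\cD$ on $\F_2^d$. It is \emph{spread} if $\Pr_{a\sim\cD}[\ip{a,v}=1]\ge1/3$ for every $v\in\F_2^d$ with $v_1=1$. For example, the uniform design is spread.

\begin{definition}[Symmetric regression]
The unknowns are a spread design $\cD$ and a symmetric matrix $S\in\F^{d\times d}$. A sample is a pair $(a,Sa)$ with $a\sim\cD$. The goal is to output $S_{11}$ exactly.
\end{definition}

In the next three theorems, $0\le\delta\le\eps^2/4$ and $L:=\min\{D,\log_2(1/\delta)\}$. Thus $L=D$ for pure privacy.

\begin{theorem}[Algorithms for symmetric regression]\label{thm:upper}
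Symmetric regression has
\begin{enumerate}
\item a polynomial-time robust estimator with sample complexity $40d$;
\item an exponential-time $(\eps,\delta)$-private estimator with $O(d+L/\eps)$ samples;
\item a polynomial-time $(\eps,\delta)$-private estimator with $O(dL/\eps)$ samples.
\end{enumerate}
\end{theorem}

The third algorithm is subsample-and-aggregate. We prove a nearly matching lower bound.

\begin{theorem}[Lower bound for symmetric regression]\label{thm:lower}
Suppose that for some constant $c>0$, symmetric regression has a polynomial-time $(\eps,\delta)$-private estimator with
\[
n\le d^{1-c}\cdot\frac{L}{\eps}
\]
samples. Then $\NP\subseteq\BPP$.
\end{theorem}

Take $\eps=1$, $\delta=0$ and $D=d$. Then $O(d)$ samples suffice for an efficient robust estimator and for an inefficient private one, but an efficient private estimator needs $d^{2-o(1)}$. The same gap occurs for a one-bit parameter with $\eps=1/d$. Some polynomial gap occurs whenever $L/\eps\ge d^{\Omega(1)}$.

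The gap does not depend on having an unknown design. The problem of \emph{learning parity with noise} (LPN) at rate $\rho$ asks to distinguish uniform samples in $\F_2^d$ from samples $(\ip{u,s}+e,\,u)$. Here $s\in\F_2^{d-1}$ is a uniform secret, and each sample uses a fresh uniform $u$ and a fresh bit $e$ of mean $\rho$.

\begin{theorem}[Lower bound for the uniform design]\label{thm:lpn}
Suppose symmetric regression with the uniform design has a polynomial-time $(\eps,\delta)$-private estimator with $n\le L/(2000\rho\eps)$ samples. Then a polynomial-time algorithm solves LPN at rate $\rho$ with advantage at least $0.04$.
\end{theorem}

We know of no such algorithm even for $\rho=(\log^2d)/d$. Hardness at that rate would make subsample-and-aggregate optimal up to a factor $O(\log^2d)$.

\paragraph{Inhomogeneous random graphs.}
Let $Q$ be a symmetric $n$-by-$n$ matrix with zero diagonal. The random graph $\mathbb G(n,Q)$ contains each edge $\{i,j\}$ independently with probability $Q_{ij}$. Its edge density is $p(Q):=\sum_{i,j}Q_{ij}/(n^2-n)$. Adding Laplace noise to the empirical density gives error $O(1/(\eps n))$ for every $Q$. For Erd\H{o}s--R\'enyi graphs, \cite{CDHS24} use robustness to do much better in polynomial time. This is not possible for all models in which robust estimation is easy.

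\begin{theorem}[Edge density estimation]\label{thm:graph}
There are constants $\gamma,C>0$ and sets $\cQ_n$ of matrices with off-diagonal entries in $[\gamma,1-\gamma]$, for all large $n$ divisible by $4$, with the following properties.
\begin{enumerate}
\item For every $Q\in\cQ_n$, a polynomial-time algorithm outputs $p(Q)$ exactly from any $\gamma$-corruption of $\mathbb G(n,Q)$, with probability $1-e^{-\Omega(n)}$.
\item For every $Q\in\cQ_n$ and $\eps\ge C\log(n)/n$, an exponential-time $\eps$-node-private algorithm outputs $p(Q)$ exactly from $\mathbb G(n,Q)$, with probability $1-O(1/n)$.
\item Let $1/n\le\eps\le n^{-c}$ for a constant $c>0$, and let $\delta\le\eps/2$. Suppose a polynomial-time $(\eps,\delta)$-node-private algorithm achieves
\[
|\hat p-p(Q)|\le\frac1{700\,\eps n}
\]
with probability at least $2/3$ for every $Q\in\cQ_n$. Then $\NP\subseteq\BPP$.
\end{enumerate}
The algorithms in the first two items do not depend on $Q$.
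\end{theorem}

Our hard instances are algebraic. The results rule out a general principle, and they make no claim about Gaussian models or block models with few blocks.

\subsection{Techniques}\label{sec:techniques}

\paragraph{Robustness from symmetry.}
Two clean samples $(a,y)$ and $(a',y')$ satisfy $\ip{a,y'}=\ip{a',y}$, because $S$ is symmetric. A sample that passes this check against most of the others has a correct first coordinate. Discarding the rest reduces robust estimation to Gaussian elimination. The check comes from verifiable secret sharing \cite{BGW88,CDM00}. The analysis needs the design to be spread, but the algorithm never tests this.

\paragraph{Private estimators certify spreadness.}
Suppose instead that some $v$ with $v_1=1$ is orthogonal to all but $k$ of the sampled vectors $a$. Adding a multiple of $vv^\top$ to $S$ changes only $k$ samples and can give $S_{11}$ any value. Privacy is required on all inputs, so a private algorithm must fail when $k\ll L/\eps$. We can see whether it fails by choosing $S$ ourselves. Hence a private estimator tells spread designs from degenerate ones. This helps to explain why certificates, such as those in \cite{HKMN23,CDHS24}, appear in efficient private algorithms. Secret sharing was earlier combined with inapproximability, for a different purpose, by Hirahara \cite{Hir22}.

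\paragraph{Hardness of certification.}
Certifying spreadness is a gap version of the nearest codeword problem. To match subsample-and-aggregate we need a gap of $d^{1-c}$, which we prove in Theorem~\ref{thm:ncp}. The classical reductions \cite{ABSS97,DKRS03} give only subpolynomial gaps. A small polynomial gap was announced by OpenAI \cite{Ope26}, using linear constraints on power sums and the low rank of the resulting Hankel matrices. We borrow that idea. We quote that work from memory, and later work may have reached the exponent we need, so we claim no priority for Theorem~\ref{thm:ncp} itself. Our proof is self-contained. It combines power sums with the encoding of Parvaresh and Vardy \cite{PV05}, as used in \cite{GUV09,KU11}, and with the passage to an extension field used by Kipnis and Shamir \cite{KS99}. The use of list decoding to obtain polynomial gaps goes back to Umans \cite{Uma99}.

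\subsection{Notation}
We write $\ip{a,y}=\sum_ia_iy_i$ and regard $\F_2$ as a subfield of $\F$. The first standard basis vector is $e_1$, and $|x|$ is the number of nonzero entries of a vector $x$. For vectors $z$ and $\nu$ we write $z^\nu=\prod_iz_i^{\nu_i}$, with $0^0=1$. A design $\cD$ is \emph{$\rho$-degenerate} if $\Pr_{a\sim\cD}[\ip{a,v}=1]\le\rho$ for some $v\in\F_2^d$ with $v_1=1$.

\subsection{Organization}
Section~\ref{sec:overview} outlines the hardness reduction. Section~\ref{sec:mechanism} analyzes the general conversion from robust to private estimators. Sections~\ref{sec:regression} and~\ref{sec:graphs} give the algorithms for symmetric regression and for random graphs. Section~\ref{sec:ncp} proves that spreadness is hard to certify, and Section~\ref{sec:lower} deduces the lower bounds. Appendix~\ref{sec:background} states the standard facts that we cite.

\section{Overview of the hardness reduction}\label{sec:overview}

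This section is informal and is not used in the proofs.

We start from quadratic equations in $r$ Boolean variables $w$. We want a linear system that has a very sparse solution if the equations are satisfiable, and only dense solutions otherwise. Pack $w$ into one element $y$ of a large field of characteristic two. The intended solution records the sequences
\[
\sigma_{\ell,\kappa}(j)=\kappa(w)\,\bigl(y^{2^\ell}\bigr)^j,\qquad 0\le j<T,
\]
where $\kappa$ is a monomial of degree at most two and $T$ is a large power of $r$. The equations on $w$ become linear constraints on these sequences.

\paragraph{Completeness.}
There are exponentially many possible $y$, so we cannot afford a coordinate for each. However, a fixed dictionary of about $T^{1+c}$ vectors expresses every vector $(1,y,\dots,y^{T-1})$ as a combination of about $T^c$ of its members. The unknowns of our system are the coefficients in this dictionary.

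\paragraph{Soundness.}
If a solution uses at most $T/4$ dictionary vectors, then all its sequences obey one short linear recurrence. They therefore come from linear functionals on a small algebra $K[Y]/(\chi)$, and they extend to all exponents $j$. This gives access to the exponentially large powers $Y^{2^\ell}$. Each $w_i$ is a linear combination of the powers $y^{2^\ell}$, so the algebra contains an element that acts as $w_i$. Reducing these elements modulo a maximal ideal gives a satisfying assignment.

\section{Exponential mechanism}\label{sec:mechanism}

We recall the conversion of \cite{HKMN23,AUZ23}, which is an instance of the exponential mechanism \cite{MT07}, and show that it is efficient if $\NP\subseteq\BPP$.

\paragraph{Setup.}
Let $f$ map datasets of size $n$, or $n$-node graphs, to $\Theta=\{0,\dots,2^D-1\}$. Define
\[
\score(\theta;X):=\min\bigl(\{n\}\cup\{\dist(X,X'):f(X')=\theta\}\bigr).
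\]
Let $u:=\lceil8/\eps\rceil$, so that $e^{\eps/10}\le1+1/u\le e^{\eps/8}$. Let $\pi_X$ be the distribution on $\Theta$ proportional to the integer weights
\[
W_X(\theta):=u^{\score(\theta;X)}\,(u+1)^{n-\score(\theta;X)}.
\]

\begin{lemma}[Privacy and utility]\label{lem:em}
Sampling from $\pi_X$ is $(\eps/4)$-private. For $0\le t<n$, with probability at least $1-2^De^{-\eps t/10}$ the sample equals $f(X')$ for some $X'$ with $\dist(X,X')\le t$.
\end{lemma}
\begin{proof}
Between inputs at distance one, each score changes by at most $1$. So each weight, and the total weight, changes by a factor of at most $e^{\eps/8}$. The value $f(X)$ has score $0$. Hence each value of score above $t$ has probability at most $(1+1/u)^{-t}\le e^{-\eps t/10}$.
\end{proof}

\begin{lemma}[Approximate sampling]\label{lem:mix}
Suppose an algorithm samples an $(\eps/2)$-private mechanism with range $\Theta$ to within total variation $\eps2^{-D}/128$ on every input. Replace its output by a uniform element of $\Theta$ with probability $1/16$. The result is $\eps$-private and is within total variation $0.07$ of the mechanism.
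\end{lemma}
\begin{proof}
The same replacement applied to the exact mechanism is $(\eps/2)$-private and gives each output probability at least $2^{-D}/16$. The sampling error changes these probabilities by factors in $[1-\eps/8,1+\eps/8]\subseteq[e^{-\eps/4},e^{\eps/4}]$. The total variation is at most $1/16+1/256$.
\end{proof}

\begin{lemma}[General conversion]\label{lem:convert}
A task that has a polynomial-time robust estimator with sample complexity $m$ has an exponential-time $\eps$-private estimator with $O(m+D/\eps)$ samples. If $\NP\subseteq\BPP$, the running time can be made polynomial.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:em} to the robust estimator $f$, with $t=n/10$ and $n=\max\{m,\lceil600D/\eps\rceil\}$. The sample from $\pi_X$ is correct with probability at least $0.98$.

The score can be computed in polynomial time with an $\NP$ oracle. Hence so can membership in the set $\{(\theta,j):1\le j\le W_X(\theta)\}$. The first coordinate of a uniform element of this set has law $\pi_X$. If $\NP\subseteq\BPP$, Fact~\ref{fact:sampling} samples it in polynomial time to the accuracy that Lemma~\ref{lem:mix} requires.
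\end{proof}

\section{Estimation for symmetric regression}\label{sec:regression}

In this section we prove Theorem~\ref{thm:upper}. Call a sequence $a_1,\dots,a_n\in\F_2^d$ \emph{good} if, for every $v\in\F_2^d$ with $v_1=1$, more than $n/5$ indices $i$ have $\ip{a_i,v}=1$.

\begin{lemma}[Good sequences]\label{lem:good}
If $n\ge40d$, then $n$ independent draws from a spread design are good with probability at least $1-e^{-n/60}$. In a good sequence, the $\F_2$-span of any $4n/5$ or more of the terms contains $e_1$.
\end{lemma}
\begin{proof}
By Hoeffding's inequality, a fixed $v$ violates the condition with probability at most $\exp(-2(2/15)^2n)$. A union bound gives $2^de^{-8n/225}\le e^{-n/60}$. If $e_1$ is outside the span of some of the terms, then some $v$ with $\ip{e_1,v}=1$ is orthogonal to all of them. In a good sequence there are fewer than $4n/5$ such terms.
\end{proof}

\subsection{Robust algorithm}

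\begin{algorithm}[Robust symmetric regression]\label{alg:robust}\mbox{}\\
\textbf{Input:} Pairs $(a_i,y_i)\in\F_2^d\times\F^d$ for $i=1,\dots,n$.
\begin{enumerate}
\item Say that $i$ and $j$ \emph{agree} if $\ip{a_i,y_j}=\ip{a_j,y_i}$. Keep $i$ if it agrees with at least $9n/10$ indices, counting itself.
\item By Gaussian elimination, find a set $I$ of kept indices with $\sum_{i\in I}a_i=e_1$.
\end{enumerate}
\textbf{Output:} $\sum_{i\in I}\ip{e_1,y_i}$, or $0$ if there is no such set.
\end{algorithm}

\begin{lemma}[Robustness]\label{lem:robust}
Let $a^\circ_1,\dots,a^\circ_n$ be good and let $S$ be symmetric. On every $\frac1{10}$-corruption of $(a^\circ_i,Sa^\circ_i)_{i\le n}$, Algorithm~\ref{alg:robust} outputs $S_{11}$.
\end{lemma}
\begin{proof}
Any two uncorrupted indices agree, since $S$ is symmetric. So all of them are kept, and $I$ exists by Lemma~\ref{lem:good}. A kept index $i$ agrees with at least $4n/5$ uncorrupted indices $j$. For each of these,
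\[
\ip{a_j,y_i}=\ip{a_i,Sa_j}=\ip{a_j,Sa_i}.
\]
The span of these $a_j$ contains $e_1$, so $\ip{e_1,y_i}=\ip{e_1,Sa_i}$. Summing over $i\in I$ gives $\ip{e_1,Se_1}=S_{11}$.
\end{proof}

\subsection{Private algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Item 1 follows from Lemmas~\ref{lem:good} and~\ref{lem:robust}.

For item 2, use Lemma~\ref{lem:convert} if $L=D$. Otherwise apply Fact~\ref{fact:stable} to Algorithm~\ref{alg:robust}. On a good sample, its output does not change within distance $n/10$, so $n=O(d+\log(1/\delta)/\eps)$ suffices.

For item 3, run Algorithm~\ref{alg:robust} on $k=\lceil C'L/\eps\rceil$ disjoint groups of $40d$ samples, where $C'$ is a large constant. Treat the outputs as votes. One sample affects one vote. By Markov's inequality, at least $0.9k$ votes are correct with probability at least $0.9$.

If $L=D$, output $\theta$ with probability proportional to $(1+1/u)^{\mathrm{votes}(\theta)}$. As in Lemma~\ref{lem:em}, this is $(\eps/4)$-private, and given $0.9k$ correct votes it errs with probability at most $2^De^{-0.08\eps k}\le0.01$. At most $k$ values receive votes, so Lemma~\ref{lem:mix} gives a polynomial-time implementation. If $L<D$, apply Fact~\ref{fact:stable} to the plurality vote with a fixed tie-breaking rule. Its distance to instability can be computed from the vote counts, and it is at least $0.4k$ when $0.9k$ votes are correct.
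\end{proof}

\section{Estimation for inhomogeneous random graphs}\label{sec:graphs}

In this section we define $\cQ_n$ and prove the first two items of Theorem~\ref{thm:graph}. Half of the nodes each store one sample of symmetric regression in their edges to the other half.

\paragraph{Setup.}
Let $N=n/2$ and $D=1$. Let $\gamma\le1/20$, $C_0$ and $\Enc$ be as in Fact~\ref{fact:code}. Put $d=\lfloor n/C_1\rfloor$, where the constant $C_1$ is a multiple of $4$ so large that, for large $n$,
\[
N\ge40d\qquad\text{and}\qquad N\ge C_0\bigl(2d+\lceil\log_2(N+1)\rceil\bigr).
\]
Take a dataset $X=(a_i,y_i)_{i\le N}$, an integer $0\le k\le N$ and a bit $b$. The symmetric matrix $Q(X,k,b)$ has zero diagonal, and its other entries are $\gamma$ with two exceptions:
\begin{itemize}
\item for $i,j\le N$, entry $(i,N+j)$ is $1-\gamma$ if bit $j$ of $\Enc(a_i,y_i,k)\in\{0,1\}^N$ is one;
\item for $i<j\le N$, entry $(i,j)$ is $1-\gamma$ if $b=1$ and $i\le k$.
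\end{itemize}
All codewords have weight $N/2$. So the edge density depends only on $k$ and $b$, and we write it as $p_{k,b}$. Counting the entries of the second kind gives
\begin{equation}\label{eq:gap}
p_{k,1}-p_{k,0}=(1-2\gamma)\,\frac{k(2N-k-1)}{n(n-1)}\ge\frac{k}{8n}.
\end{equation}
Let $\cQ_n$ consist of all $Q(X,k,S_{11})$ with $X=(a_i,Sa_i)_{i\le N}$, where $a_1,\dots,a_N$ is good and $S\in\F_2^{d\times d}$ is symmetric.

\subsection{Robust algorithm}

\begin{algorithm}[Robust edge density estimation]\label{alg:graph}\mbox{}\\
\textbf{Input:} An $n$-node graph.
\begin{enumerate}
\item For each $i\le N$, decode the adjacency vector between node $i$ and nodes $N+1,\dots,2N$ to a triple $(a_i,y_i,k_i)$. Use a default triple if decoding fails.
\item Let $k$ be the most frequent $k_i$. Let $b$ be the output of Algorithm~\ref{alg:robust} on $(a_i,y_i)_{i\le N}$.
\end{enumerate}
\textbf{Output:} $p_{k,b}$.
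\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:graph}, item 1]
Before corruption, each adjacency vector is its codeword with every bit flipped independently with probability $\gamma$. With probability at least $1-Ne^{-2\gamma^2N}$, none has more than $2\gamma N$ flips. Assume this, and let any $\gamma n=2\gamma N$ nodes be rewired. If node $i$ is not rewired, its vector has at most $4\gamma N$ errors and is decoded correctly. So at most $2\gamma N\le N/10$ triples are wrong. Hence $k$ is correct, and $b$ is correct by Lemma~\ref{lem:robust}.
\end{proof}

\subsection{Private algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:graph}, item 2]
Let $f$ return the pair $(k,b)$ computed by Algorithm~\ref{alg:graph}. It takes $O(n)$ values. On the event used above, $f$ is correct on all graphs within distance $\gamma n$ of the input. Lemma~\ref{lem:em} with $t=\gamma n$ then gives the correct pair except with probability $O(n)\,e^{-\eps\gamma n/10}$. This is $O(1/n)$ for $C=20/\gamma$.
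\end{proof}

\section{Hardness of certifying spreadness}\label{sec:ncp}

A \emph{quadratic system} is a list $\Phi$ of polynomials of degree at most two in $\F_2[w_1,\dots,w_r]$. It is satisfiable if they have a common zero in $\F_2^r$. Deciding this is $\NP$-complete \cite{GJ79}. We assume that $\Phi$ contains $w_i^2-w_i$ for every $i$. By adding unused variables, we may also assume that $r$ exceeds any given constant.

\begin{theorem}[Nearest codeword]\label{thm:ncp}
For every $c>0$, a deterministic polynomial-time algorithm maps $\Phi$ to a matrix $B\in\F_2^{d\times d}$, with $d\ge r$, such that:
\begin{itemize}
\item if $\Phi$ is satisfiable, then $|Bv|\le d^{c}$ for some $v\in\F_2^d$ with $v_1=1$;
\item otherwise, $|Bv|\ge d^{1-c}$ for every $v\in\F_2^d$ with $v_1=1$.
\end{itemize}
\end{theorem}

The minimum of $|Bv|$ over these $v$ is the distance from the first column of $B$ to the code spanned by the others. We build a linear system in Section~\ref{sec:system}, analyze it in Sections~\ref{sec:complete} and~\ref{sec:sound}, and pass to binary matrices and designs in Section~\ref{sec:binary}.

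\subsection{Linear system}\label{sec:system}

\paragraph{Parameters.}
Fix an integer $s\ge2$ with $(s+7)/s^2\le c$. Set
\[
h:=r^s,\qquad T:=h^s,\qquad \ell_0:=\lceil\log_2T\rceil.
\]
Let $q$ be the least power of two with $q\ge2shr$. Let $K=\F_q(\xi)$ be an extension of $\F_q$ of degree $r$. It can be constructed in deterministic polynomial time \cite{Sho90}. The elements $\omega_i:=\xi^{i-1}$, for $1\le i\le r$, are linearly independent over $\F_2$.

For $0\le j<T$, let $[j]\in\{0,\dots,h-1\}^s$ be the vector of base-$h$ digits of $j$. For $\nu=(\nu_0,\dots,\nu_{s-1})$, let $\val(\nu):=\sum_i\nu_ih^i$. Note that $\val([j]+[j'])=j+j'$.

\paragraph{Unknowns.}
There is an unknown $x_{\ell,\kappa,z}\in K$ for each level $0\le\ell<\ell_0+r$, each monomial $\kappa$ of degree at most two in $w_1,\dots,w_r$, and each $z\in\F_q^s$. Monomials are formal, so $w_i^2$ and $w_i$ are different, and $\kappa=1$ is included. Define the linear forms
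\[
\mu_{\ell,\kappa}(\nu):=\sum_{z\in\F_q^s}x_{\ell,\kappa,z}\,z^\nu,
\qquad
\sigma_{\ell,\kappa}(j):=\mu_{\ell,\kappa}([j]),
\qquad
\tau(x):=\sigma_{0,1}(0).
\]
We extend this notation linearly to all polynomials $\kappa$ of degree at most two.

\paragraph{Constraints.}
For all levels and monomials for which the terms are defined, and for $j,j'\ge0$, we require
\begin{align}
\mu_{\ell,\kappa}([j]+[j'])&=\sigma_{\ell,\kappa}(j+j') &&\text{if } j+j'<T,\label{eq:hankel}\\
\sigma_{\ell+1,\kappa}(j)&=\sigma_{\ell,\kappa}(2j) &&\text{if } 2j<T,\label{eq:square}\\
\sum_{i=1}^r\omega_i^{2^\ell}\,\sigma_{\ell,\kappa w_i}(j)&=\sigma_{\ell,\kappa}(j+1) &&\text{if } \deg\kappa\le1,\ j+1<T,\label{eq:shift}\\
\sigma_{0,F}(j)&=0 &&\text{if } F\in\Phi,\ j<T.\label{eq:clause}
\end{align}
These are polynomially many homogeneous linear equations over $K$.

\subsection{Completeness}\label{sec:complete}

\begin{lemma}[Sparse representation of powers]\label{lem:sparse}
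For every $y\in K$ there is a function $\lambda_y:\F_q^s\to K$, nonzero at no more than $q$ points, such that
\[
\sum_z\lambda_y(z)\,z^\nu=y^{\val(\nu)}\qquad\text{for all }\nu\in\{0,\dots,2h-2\}^s.
\]
\end{lemma}
\begin{proof}
For $0\le i<s$, write $y^{h^i}=g_i(\xi)$, where $g_i$ is a polynomial over $\F_q$ of degree less than $r$. The polynomial $\prod_ig_i^{\nu_i}$ has degree less than $2shr\le q$, and its value at $\xi$ is $y^{\val(\nu)}$. Let $(E_p)_{p\in\F_q}$ be the Lagrange basis polynomials for the points of $\F_q$. Interpolation gives
\[
y^{\val(\nu)}=\sum_{p\in\F_q}E_p(\xi)\prod_{i}g_i(p)^{\nu_i}.
\]
Let $\lambda_y(z)$ be the sum of $E_p(\xi)$ over those $p$ with $(g_0(p),\dots,g_{s-1}(p))=z$.
\end{proof}

\begin{lemma}[Completeness]\label{lem:complete}
If $\Phi$ is satisfiable, the system has a solution with $\tau(x)=1$ in which, for each $\ell$ and $\kappa$, at most $q$ of the entries $x_{\ell,\kappa,z}$ are nonzero.
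\end{lemma}
\begin{proof}
Let $w\in\F_2^r$ satisfy $\Phi$. Put $y=\sum_iw_i\omega_i$ and $y_\ell=y^{2^\ell}$. Squaring is additive and fixes $\F_2$, so $y_\ell=\sum_iw_i\omega_i^{2^\ell}$. Set $x_{\ell,\kappa,z}=\kappa(w)\lambda_{y_\ell}(z)$. By Lemma~\ref{lem:sparse},
\[
\mu_{\ell,\kappa}(\nu)=\kappa(w)\,y_\ell^{\val(\nu)}
\]
for every $\nu$ that occurs in the system. This gives \eqref{eq:hankel} and $\tau(x)=1$. Constraints \eqref{eq:square}, \eqref{eq:shift} and \eqref{eq:clause} follow from $y_{\ell+1}=y_\ell^2$, from the formula for $y_\ell$, and from $F(w)=0$, respectively.
\end{proof}

\subsection{Soundness}\label{sec:sound}

\begin{lemma}[Soundness]\label{lem:sound}
If the system has a solution $x$ with $\tau(x)\ne0$ and $|x|\le T/4$, then $\Phi$ is satisfiable.
\end{lemma}
\begin{proof}
\emph{Step 1: a common recurrence.}
Let $Z$ be the set of $z$ for which some $x_{\ell,\kappa,z}$ is nonzero. Then $1\le|Z|\le T/4$. The $|Z|+1$ vectors $(z^{[j]})_{z\in Z}$, for $0\le j\le|Z|$, are linearly dependent, and the first is nonzero. So there is a monic polynomial $\chi=\sum_{j\le k}\chi_jY^j\in K[Y]$ of degree $1\le k\le T/4$ such that $\sum_j\chi_jz^{[j]}=0$ for all $z\in Z$. By \eqref{eq:hankel}, whenever $j'+k<T$,
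\begin{equation}\label{eq:rec}
\sum_{j\le k}\chi_j\,\sigma_{\ell,\kappa}(j+j')=\sum_{z\in Z}x_{\ell,\kappa,z}\,z^{[j']}\sum_{j\le k}\chi_jz^{[j]}=0.
\end{equation}
Let $\cA:=K[Y]/(\chi)$. Let $\phi_{\ell,\kappa}:\cA\to K$ be the $K$-linear functional with $\phi_{\ell,\kappa}(Y^j)=\sigma_{\ell,\kappa}(j)$ for $j<k$. By \eqref{eq:rec} and induction on $j$, this identity holds for all $j<T$. The functionals depend linearly on $\kappa$. Write $\phi_\kappa$ for $\phi_{0,\kappa}$. Then $\phi_1(1)=\tau(x)\ne0$, and \eqref{eq:clause} gives $\phi_F=0$ for all $F\in\Phi$.

\medskip
\emph{Step 2: reaching large exponents.}
We claim that for all levels $\ell$ and all $j\ge0$,
\begin{equation}\label{eq:ladder}
\phi_{\ell,\kappa}(Y^j)=\phi_\kappa\bigl(Y^{2^\ell j}\bigr).
\end{equation}
By induction on $\ell$, it suffices to show that $\phi_{\ell+1,\kappa}(Y^j)=\phi_{\ell,\kappa}(Y^{2j})$ for all $j\ge0$. As a sequence in $j$, the left side satisfies the linear recurrence with characteristic polynomial $\chi$. By the Cayley--Hamilton theorem, the right side satisfies the one given by the characteristic polynomial $\tilde\chi$ of multiplication by $Y^2$ on $\cA$. Their difference satisfies the recurrence of $\chi\tilde\chi$, which is monic of degree $2k$. For $j<2k$ we have $2j<T$, so the difference vanishes by \eqref{eq:square}. It therefore vanishes for all $j$.

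Next, \eqref{eq:shift} for $j<k$ shows that the functionals $\sum_i\omega_i^{2^\ell}\phi_{\ell,\kappa w_i}$ and $g\mapsto\phi_{\ell,\kappa}(Yg)$ agree on a basis of $\cA$. So they agree on $Y^j$ for all $j\ge0$. Let $\cA_\ell$ be the $K$-subalgebra of $\cA$ spanned by the powers $Y^{2^\ell j}$ with $j\ge0$. Using \eqref{eq:ladder} on both sides, we obtain
\begin{equation}\label{eq:mult}
\sum_{i=1}^r\omega_i^{2^\ell}\,\phi_{\kappa w_i}(g)=\phi_\kappa\bigl(Y^{2^\ell}g\bigr)
\qquad\text{for all }g\in\cA_\ell\text{ and }\deg\kappa\le1.
\end{equation}

\medskip
\emph{Step 3: the subalgebras stabilize.}
Clearly $\cA_{\ell+1}\subseteq\cA_\ell$. Squaring is a bijection of the finite field $K$, so $\cA_\ell$ is the image of the additive map $g\mapsto g^{2^\ell}$ on $\cA$. A nilpotent element $g$ of the $k$-dimensional algebra $\cA$ satisfies $g^k=0$. For $\ell\ge\ell_0$ we have $2^\ell\ge k$, so the kernel of this map is exactly the set of nilpotent elements. The finite sets $\cA_\ell$ with $\ell\ge\ell_0$ thus have the same size, and so they are equal. Call this algebra $\cA_*$. It contains $1$ and $Y^{2^\ell}$ for every $\ell\ge\ell_0$.

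\medskip
\emph{Step 4: extracting an assignment.}
The $r$-by-$r$ matrix $(\omega_i^{2^\ell})$, with $1\le i\le r$ and $\ell_0\le\ell<\ell_0+r$, is invertible. Otherwise a nonzero polynomial $\sum_{t<r}\beta_tU^{2^t}\in K[U]$ would vanish at every $\omega_i^{2^{\ell_0}}$. It is additive, so it would vanish on their $\F_2$-span. That span has $2^r$ elements, while the degree is at most $2^{r-1}$.

Multiply the $r$ equations \eqref{eq:mult} with $\ell\ge\ell_0$ by the inverse of this matrix. This gives elements $R_1,\dots,R_r\in\cA_*$, each a $K$-linear combination of the $Y^{2^\ell}$, such that
\[
\phi_{\kappa w_i}(g)=\phi_\kappa(R_i\,g)\qquad\text{for all }g\in\cA_*\text{ and }\deg\kappa\le1.
\]
Applying this at most twice to each monomial shows that $\phi_\kappa(g)=\phi_1(\kappa(R)\,g)$ for every polynomial $\kappa$ of degree at most two and every $g\in\cA_*$. Hence for each $F\in\Phi$, the element $F(R)$ lies in the ideal
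\[
J:=\{g'\in\cA_*:\phi_1(g'g)=0\text{ for all }g\in\cA_*\}.
\]
This ideal is proper, because $\phi_1(1)\ne0$. Take a maximal ideal that contains $J$. In the quotient field, the images of $R_1,\dots,R_r$ are a common zero of $\Phi$. They satisfy $w_i^2=w_i$, so they lie in $\F_2$.
\end{proof}

\subsection{From linear systems to designs}\label{sec:binary}

\begin{proof}[Proof of Theorem~\ref{thm:ncp}]
Write every unknown in an $\F_2$-basis of $K$, and let $d$ be the total number of bits. The solutions form a subspace $V\subseteq\F_2^d$ that can be computed in polynomial time. Let $\bar\tau:V\to\F_2$ be $\tau$ followed by an $\F_2$-linear map $K\to\F_2$ that sends $1$ to $1$.

For large $r$ there are at most $2r$ levels, $r^2$ monomials, and $r^2$ bits per element of $K$. Also $h\le q<4shr$. Therefore
\[
T\le d\le2r^5q^s\le r^{s+6}\,T
\qquad\text{and}\qquad
r^{s+7}=T^{(s+7)/s^2}\le d^c.
\]
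If $\Phi$ is satisfiable, Lemma~\ref{lem:complete} gives a vector in $V$ with $\bar\tau=1$ and weight at most $2r^5q\le r^{s+7}\le d^c$. If not, Lemma~\ref{lem:sound} shows that every vector in $V$ with $\bar\tau=1$ has weight more than $T/4\ge d/r^{s+7}\ge d^{1-c}$.

If $\bar\tau$ vanishes on $V$, then $\Phi$ is unsatisfiable, and we output the matrix with first column all ones and other columns zero. Otherwise, let the first column of $B$ be any vector in $V$ with $\bar\tau=1$. Let the other columns be a basis of $\ker\bar\tau$, padded with zero columns. Then $\{Bv:v_1=1\}$ is exactly the set of vectors in $V$ with $\bar\tau=1$.
\end{proof}

\begin{corollary}[Hard designs]\label{cor:design}
For every $c>0$, a polynomial-time algorithm maps $\Phi$ to an efficient sampler for a design $\cD_\Phi$ on $\F_2^d$, with $d\ge r$. If $\Phi$ is satisfiable, then $\cD_\Phi$ is $d^{-1+c}$-degenerate. Otherwise it is spread.
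\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:ncp} with $c/3$ in place of $c$. To sample $a$, draw $\Delta=\lceil2d^{c/3}\rceil$ independent uniform rows of $B$ and add up a uniformly random subset of them. For every $v$,
\[
\Pr[\ip{a,v}=1]=\tfrac12\Bigl(1-\bigl(1-|Bv|/d\bigr)^\Delta\Bigr).
\]
If $|Bv|\ge d^{1-c/3}$, this is at least $(1-e^{-2})/2>1/3$. If $|Bv|\le d^{c/3}$, it is at most $\Delta d^{c/3-1}/2$, which is at most $d^{-1+c}$ for large $d$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We now prove Theorems~\ref{thm:lower}, \ref{thm:lpn} and~\ref{thm:equiv}, and the last item of Theorem~\ref{thm:graph}. All of them use the following standard packing argument.

\begin{lemma}[Packing]\label{lem:pack}
Let $\Lambda\ge1$, and let $\cM$ be $(\eps,\delta)$-private with $\delta\le\eps2^{-\Lambda}$. Let $(X_b)$ be inputs indexed by a finite set of size at least $2^\Lambda$, all within distance $\Lambda/(10\eps)$ of one input $X_*$. Then $\Pr[\cM(X_b)=b]\le0.61$ for a uniformly random $b$.
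\end{lemma}
\begin{proof}
Apply the privacy inequality along a shortest path from $X_b$ to $X_*$ and sum the geometric series. This gives
\[
\Pr[\cM(X_b)=b]\le e^{\Lambda/10}\Pr[\cM(X_*)=b]+\delta\,\frac{e^{\Lambda/10}-1}{e^\eps-1}.
\]
Since $e^\eps-1\ge\eps$, the average over $b$ is at most $2^{-\Lambda}(2e^{\Lambda/10}-1)$. This decreases in $\Lambda$ and is below $0.61$ at $\Lambda=1$.
\end{proof}

\subsection{Lower bounds for symmetric regression}

Let $\cM$ be an $(\eps,\delta)$-private algorithm on $n$ samples, with $\delta\le\eps^2/4$.

\begin{algorithm}[Testing a design]\label{alg:test}\mbox{}\\
\textbf{Input:} Independent draws $a_1,\dots,a_n$ from a design $\cD$.\\
Draw a uniform symmetric matrix $S\in\F^{d\times d}$ and run $\cM$ on $(a_i,Sa_i)_{i\le n}$.\\
\textbf{Output:} Accept if $\cM$ returns $S_{11}$.
\end{algorithm}

\begin{lemma}[Privacy implies certification]\label{lem:test}
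If $\cD$ is $\rho$-degenerate and $n\le L/(2000\rho\eps)$, then Algorithm~\ref{alg:test} accepts with probability at most $0.62$.
\end{lemma}
\begin{proof}
Let $v$ witness degeneracy, and let $H=\{i:\ip{a_i,v}=1\}$. By Markov's inequality, $|H|\le L/(20\eps)$ except with probability $20\eps\rho n/L\le0.01$.

Since $v_1=1$, every symmetric matrix can be written uniquely as $S=S_0+b\,vv^\top$, where $S_0$ is symmetric with $(S_0)_{11}=0$ and $b=S_{11}$. So $b$ is uniform in $\F$ and independent of $S_0$ and the $a_i$. Condition on $S_0$ and on $a_1,\dots,a_n$ with $|H|\le L/(20\eps)$. The input to $\cM$ is
\[
X_b=\bigl(a_i,\ S_0a_i+b\,\ip{a_i,v}\,v\bigr)_{i\le n},
\]
which differs from $X_0$ only at positions in $H$. Let $\Lambda=\max\{1,L/2\}$. Then $|\F|\ge2^\Lambda$ and $|H|\le\Lambda/(10\eps)$. Also $\delta=\sqrt\delta\cdot\sqrt\delta\le(\eps/2)\,2^{-L/2}\le\eps2^{-\Lambda}$. By Lemma~\ref{lem:pack}, the conditional acceptance probability is at most $0.61$.
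\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\cM$ be the assumed estimator. Given $\Phi$, apply Corollary~\ref{cor:design} with $c/2$ in place of $c$, and run Algorithm~\ref{alg:test} on $\cD_\Phi$. This takes polynomial time.

If $\Phi$ is unsatisfiable, then $\cD_\Phi$ is spread. The estimator is then correct with probability at least $2/3$ for every $S$, so the test accepts with probability at least $2/3$. If $\Phi$ is satisfiable, then $\cD_\Phi$ is $\rho$-degenerate with $\rho=d^{-1+c/2}$. For large $d$,
\[
n\le d^{-c/2}\,\frac{L}{\rho\eps}\le\frac{L}{2000\rho\eps},
\]
so the test accepts with probability at most $0.62$. A constant number of repetitions decides satisfiability with bounded error.
\end{proof}

The datasets compared in Lemma~\ref{lem:test} have the same vectors $a_i$. So the lower bound holds even if the design is public and only the responses $Sa_i$ must be protected.

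\begin{proof}[Proof of Theorem~\ref{thm:lpn}]
Run Algorithm~\ref{alg:test} on the given samples. On uniform samples it accepts with probability at least $2/3$. For each secret $s$, the noisy parity distribution is $\rho$-degenerate, with witness $v=(1,s)$. There the test accepts with probability at most $0.62$, by Lemma~\ref{lem:test}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Lemma~\ref{lem:convert} shows that (a) implies (b). Statement (b) implies (c) with $c=1$. Now assume (c), where we may take $c\le1$. Apply it to symmetric regression with $D=d$, which has $m=40d$ by Theorem~\ref{thm:upper}. We obtain a polynomial-time $1$-private estimator with $O(d^{2-c})$ samples. For large $d$ this is at most $d^{1-c/2}L$, so Theorem~\ref{thm:lower} gives (a).
\end{proof}

\subsection{Lower bound for inhomogeneous random graphs}

\begin{proof}[Proof of Theorem~\ref{thm:graph}, item 3]
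Given $\Phi$, take the design $\cD_\Phi$ on $\F_2^d$ from Corollary~\ref{cor:design}, with $c/2$ in place of $c$. Set $n=C_1d$, $N=n/2$ and $k=\lfloor1/(20\eps)\rfloor$. For large $n$ we have $1/(40\eps)\le k\le N$.

Draw $a_1,\dots,a_N\sim\cD_\Phi$ and a uniform symmetric $S\in\F_2^{d\times d}$. Put $X=(a_i,Sa_i)_{i\le N}$ and $b=S_{11}$. Run the assumed algorithm on a sample from $\mathbb G(n,Q(X,k,b))$ to get $\hat p$. Let $\hat b$ be the bit that minimizes $|\hat p-p_{k,\hat b}|$, and accept if $\hat b=b$.

Suppose $\Phi$ is unsatisfiable. By Lemma~\ref{lem:good}, $Q(X,k,b)\in\cQ_n$ with probability $1-o(1)$. By \eqref{eq:gap}, $p_{k,1}-p_{k,0}\ge1/(320\eps n)$, which is more than twice the assumed error. So we accept with probability at least $2/3-o(1)$.

Suppose $\Phi$ is satisfiable, and define $v$, $H$, $S_0$ and $X_b$ as in Lemma~\ref{lem:test}. By Markov's inequality, $|H|\le1/(20\eps)$ except with probability $20\eps Nd^{-1+c/2}=O(n^{-c/2})$. Generate the graph by comparing each entry of the matrix with an independent uniform number in $[0,1]$. Condition on these numbers, on $S_0$, and on $a_1,\dots,a_N$ with $|H|\le1/(20\eps)$. The graph is now a function $G_b$ of the uniform bit $b$. The matrices $Q(X_0,k,0)$ and $Q(X_1,k,1)$ agree outside the rows and columns in $H\cup\{1,\dots,k\}$. Hence $\dist(G_0,G_1)\le1/(10\eps)$. The map from the graph to $\hat b$ is $(\eps,\delta)$-node-private, so Lemma~\ref{lem:pack} applies with $\Lambda=1$. We accept with probability at most $0.61+o(1)$.

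Repeating the test a constant number of times decides satisfiability with bounded error.
\end{proof}

\appendix
\section{Background}\label{sec:background}

\begin{fact}[Releasing a stable value \cite{DL09,TS13}]\label{fact:stable}
Let $f$ be a function on datasets and let $0<\delta\le1/2$. The distance to instability of $X$ is the least $\dist(X,X')$ with $f(X')\ne f(X)$. There are an absolute constant $C$ and an $(\eps,\delta)$-private mechanism that outputs $f(X)$ with probability at least $0.99$ whenever this distance is at least $C\log(1/\delta)/\eps$. The mechanism runs in polynomial time given $f(X)$ and the distance.
\end{fact}

\begin{fact}[Almost uniform generation \cite{JVV86,Zac88}]\label{fact:sampling}
For each input $X$, let $U_X$ be a nonempty set of strings of polynomial length. Suppose membership in $U_X$ can be decided in polynomial time, given $X$ and an $\NP$ oracle. If $\NP\subseteq\BPP$, then the uniform distribution on $U_X$ can be sampled to within total variation $2^{-t}$ in time polynomial in $t$ and the length of $X$.
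\end{fact}

Indeed, the generator of \cite{JVV86} does this with an oracle in the polynomial hierarchy. If $\NP\subseteq\BPP$, the whole hierarchy is contained in $\BPP$ \cite{Zac88}, so each oracle call can be simulated with exponentially small error.

\begin{fact}[Balanced codes]\label{fact:code}
There are a constant $C_0$ and a dyadic constant $0<\gamma\le1/20$ with the following property. For every $t$ and every even $N\ge C_0t$, there is a map $\Enc:\{0,1\}^t\to\{0,1\}^N$ all of whose values have weight $N/2$. It can be evaluated, and decoded from $4\gamma N$ errors, in deterministic polynomial time.
\end{fact}

To obtain it, take an explicit binary code of constant rate that can be decoded efficiently from a constant fraction of errors \cite{Spi96}. Pad the message to length $\Theta(N)$ and the codeword to length $N/2$. Then replace each bit $b$ by the pair $(b,1-b)$.

\end{document}
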